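\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\sA}{\mathcal A}
\newcommand{\sE}{\mathcal E}
\newcommand{\sK}{\mathcal K}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sO}{\mathcal O}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sY}{\mathcal Y}
\newcommand{\BF}{\mathbb F}
\newcommand{\BL}{\mathbb L}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\bd}{\mathbf d}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
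\newcommand{\fk}{\mathfrak k}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{Langlands Duality for Indecomposable Parabolic Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a curve over $\BF_q$ and $G$ a split semisimple group with Weyl group $W$. We prove that, if $q\equiv1 \pmod{|W|}$, then $G$ and its Langlands dual have the same number of indecomposable parabolic bundles on $X$, for arbitrary parabolic types. These are plain counts of isomorphism classes, with no stability condition, gerbe or weight. For symplectic and orthogonal groups and every odd $q$, we obtain an infinite product identity for self-dual vector bundles on $X$, which extends Jacobi's \emph{aequatio identica satis abstrusa} from genus one to every genus. The proof uses $p$-adic integration on Hitchin systems with tamely ramified structure group, and then exchanges the roles of inertia and Frobenius.
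\end{abstract}
\maketitle

\section{Introduction}

Mirror symmetry predicts that the Hitchin systems of a semisimple group $G$ and of its Langlands dual $G^\vee$ have the same numerical invariants, once these are suitably defined. For $\SL_n$ and $\PGL_n$, Hausel and Thaddeus \cite{HT03} proposed to compare stringy Hodge numbers twisted by a gerbe. Their conjecture was proved by Groechenig, Wyss and Ziegler \cite{GWZa}. Its version for arbitrary parabolic types was proved by Su, Wang and Wen \cite{SWW} and by Shen \cite{Shen}. Each of these theorems needs a generic stability condition, and involves gerbes and orbifold corrections.

We prove a mirror identity, for all semisimple groups and all parabolic types, in which none of these devices appears. It is a statement about the bundles themselves.

Let $X$ be a smooth projective geometrically connected curve over $k=\BF_q$, and let $G$ be a split semisimple group over $k$. Fix a finite set $D$ of closed points, possibly empty, and a standard parabolic subgroup $P_x\subset G$ for each $x\in D$. Let $P_x^\vee\subset G^\vee$ correspond to the same set of vertices of the Dynkin diagram.

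\begin{definition}
A \emph{parabolic $G$-bundle of type $P$} is a $G$-torsor $E$ on $X$ with a point of $E_x/P_x$ over the residue field of each $x\in D$. It is \emph{indecomposable} if its automorphism group contains no nontrivial $k$-split torus. We write $\Ind(G,P)$ for the set of isomorphism classes of indecomposable parabolic $G$-bundles of type $P$, of all degrees.
\end{definition}

Equivalently, the parabolic bundle has no reduction, defined over $k$, to a proper standard Levi subgroup. Our main result is the following (see Theorem \ref{thm:main}).

\begin{theorem}\label{thm:A}
If $q\equiv 1\pmod{|W|}$, then the sets $\Ind(G,P)$ and $\Ind(G^\vee,P^\vee)$ are finite and
\[
|\Ind(G,P)|=|\Ind(G^\vee,P^\vee)|.
\]
\end{theorem}

The statement becomes false if one counts absolutely indecomposable bundles (Example \ref{ex:elliptic}). Some congruence on $q$ is necessary (Example \ref{ex:congruence}), although we do not claim that ours is the weakest one. The proof does not produce a bijection.

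For $\Sp_{2n}$ and $\SO_{2n+1}$ the duality has consequences for vector bundles. Let $o_n$ be the number of indecomposable vector bundles of rank $n$ on $X$ that admit a nondegenerate symmetric form with values in $\sO_X$, but no nondegenerate alternating one. Define $s_n$ by exchanging ``symmetric'' and ``alternating''.

\begin{theorem}\label{thm:B}
For every curve $X$ over a finite field of odd order,
\begin{equation}\label{eq:jacobi}
\prod_{n\ge1}(1+t^n)^{2o_n}-\prod_{n\ge1}\bigl(1+(-t)^n\bigr)^{2o_n}
=4o_1\,t\prod_{n\ge1}(1+t^n)^{2s_n}.
\end{equation}
Moreover, for every $n$, the curve carries equally many indecomposable $\Sp_{2n}$-bundles and $\SO_{2n+1}$-bundles.
\end{theorem}

Thus the numbers of orthogonal indecomposables determine the numbers of symplectic ones, by a formula that does not involve $q$ or the genus. On an elliptic curve with four rational $2$-torsion points, $o_n=4$ for odd $n$, $s_n=4$ for even $n$, and the other numbers vanish. Then \eqref{eq:jacobi} is Jacobi's identity
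\[
\prod_{n\ge1}(1+t^{2n-1})^8-\prod_{n\ge1}(1-t^{2n-1})^8=16t\prod_{n\ge1}(1+t^{2n})^8 .
\]

The proof takes place over the local field $k(\!(\varpi)\!)$, whose tame Galois group is generated by an inertia element $\tau$ and a Frobenius element $\sigma$. We first show that dual Hitchin systems have equal volumes when both $\tau$ and $\sigma$ act on the structure group by outer automorphisms. The stacks that occur are in general neither separated nor Deligne--Mumford, but they satisfy the valuative criterion for Galois-invariant points. We then identify a signed sum of these volumes with a count $e_\tau$ of parabolic bundles, equipped with lifts of $\tau$ and $\sigma$, for which $\tau$ fixes no noncentral cocharacter of the automorphism group. The number of indecomposable bundles is the count $e_\sigma$ defined by the same condition on $\sigma$. Finally, we prove a relation between the numbers $e_\tau$ and $e_\sigma$ of all Levi subgroups, with coefficients that depend only on the Weyl group. Outer automorphisms of Levi subgroups appear in this relation, which is why the first step must allow them even when $G$ is split.

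Several ingredients come from earlier work. The duality of generic Hitchin fibers is due to Hausel--Thaddeus in type $A$, and to Donagi--Pantev \cite{DP} and Chen--Zhu \cite{CZ} in general. The integration method is that of Groechenig, Wyss and Ziegler. When $\tau$ acts trivially on $G$, our Theorem \ref{thm:vol} is essentially their identity for twisted inertia stacks \cite{GWZb}. Counting absolutely indecomposable objects on a generic fiber of a moment map goes back to Crawley-Boevey and Van den Bergh \cite{CBV}, and averaging over a Weyl group to Hausel, Letellier and Rodriguez-Villegas \cite{HLR}. These ideas were applied to vector bundles in \cite{Sch,DGT} and to $G$-bundles by Jakob and Yun \cite{JY}. Our Proposition \ref{prop:count} is an equivariant form of the argument of Jakob and Yun. None of these papers compares the numbers of bundles for dual groups.

A cohomological mirror symmetry for general $G$, in terms of BPS sheaves on loop stacks, is conjectured in \cite{BDIKP}; see also \cite{Kin}. The number $e_\tau$ is a counting analogue of that invariant, but we neither use nor prove the conjecture. In physics, Henningson and Wyllard \cite{HW} found that $S$-duality on the three-torus leads to Jacobi's identity. Kojima and Tachikawa \cite{KT} study a related reciprocity for homomorphisms from finite subgroups of $\mathrm{SU}(2)$. To our knowledge, Theorems \ref{thm:A} and \ref{thm:B} have not been stated before.

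Section \ref{sec:bundles} defines $e_\tau$ and $e_\sigma$ and introduces the Hitchin systems. Section \ref{sec:volumes} compares their volumes. Section \ref{sec:mirror} converts volumes into counts of bundles and proves the two theorems.

\section{Parabolic Bundles and Hitchin Systems}\label{sec:bundles}

\subsection{Parabolic data and their duals}

From now on the characteristic $p$ of $k$ is odd. Let $g$ be the genus of $X$ and $\bar X=X_{\bar k}$. Put $F=k(\!(\varpi)\!)$. Let $F^t$ be its maximal tame extension, with ring of integers $\sO^t$ and Galois group $\Gamma$. Choose a topological generator $\tau$ of inertia and a Frobenius element $\sigma$ fixing a compatible system of roots of $\varpi$. Then $\sigma\tau\sigma^{-1}=\tau^q$.

Let $G$ be a pinned connected reductive group over $\bar k$, with maximal torus $T$, simple roots $\Delta$, Weyl group $W$ and center $Z$. Put $V_G=X_*(Z^\circ)\otimes\BR$. An action of $\Gamma$ on the based root datum gives a semilinear action on $G$, by composing the Galois action on the split form with pinned automorphisms.

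\begin{definition}\label{def:datum}
A \emph{datum} $\bd$ consists of such a group $G$, a continuous action of $\Gamma$ on its based root datum, a finite $\sigma$-stable set $D\subset X(\bar k)$, and standard parabolic subgroups $P_y$ for $y\in D$, with $P_{\gamma y}=\gamma(P_y)$ for all $\gamma\in\Gamma$. We require that $V_G^\Gamma=0$, and that $X_*(T)$ has a symmetric integral form of discriminant prime to $p$ that is invariant under $W$ and $\Gamma$. We also require one of the following.
\begin{itemize}
\item[(a)] $\Gamma$ acts on the root datum through a group of order prime to $p$, and $m|W|$ divides $q-1$, where $m$ is the order of $\tau$ on the root datum.
\item[(b)] $G$ is $\Sp_{2n}$ or $\SO_{2n+1}$, and $\Gamma$ acts trivially on the root datum.
\end{itemize}
\end{definition}

The dual root datum and the subgroups $P_y^\vee$ define the \emph{dual datum} $\bd^\vee$. In both cases $\tau$ and $\sigma$ commute on $\bar X$ and on $G$, and $p$ is very good for $G$. Hence $\fg=\Lie Z\oplus\fg_{\rm der}$, and the form on $X_*(T)$ induces a nondegenerate invariant form $\kappa$ on $\fg$ that is compatible with $\Gamma$.

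\subsection{Two counting problems}

Let $\sE=(E,(f_y)_{y\in D})$, with $f_y\in E_y/P_y$, be a parabolic bundle on $\bar X$, and put $A=\Aut(\sE)$. For $\gamma\in\Gamma$, a \emph{$\gamma$-automorphism} of $\sE$ is an automorphism of the scheme $E$ that covers $\gamma$ on $\bar X$, is compatible with $\gamma$ on $G$, and preserves the flags. A \emph{$\gamma$-component} is a class of $\gamma$-automorphisms modulo $A^\circ(\bar k)$.

An \emph{equivariant} bundle is one with a continuous action of $\Gamma$ by such automorphisms. Then $\tau$ acts with finite order prime to $p$. Its fixed points are preserved by $\sigma$, and so are defined over $k$.

\begin{lemma}\label{lem:aut}
\begin{enumerate}
\item The group $A$ is smooth. Evaluation at any point of $\bar X$ is injective on tori of $A$ and kills no nonzero semisimple element of $\Lie A$.
\item Every $\tau$-component $\bar\tau$ satisfies $\bar\tau^{q-1}=1$.
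\end{enumerate}
\end{lemma}

\begin{proof}
Since $p$ is very good, there is a $G$-equivariant map $G\to\fg$ that sends $1$ to $0$ and is \'etale there \cite{BR}. A parabolic subgroup is the attractor of a cocharacter, so it is mapped to its Lie algebra. Hence the formal neighborhood of $1$ in $A$ is isomorphic to that of $0$ in the vector space $\Lie A$, and $A$ is smooth. The rest of (1) holds because invariant functions of an automorphism, or of a section of $\ad E$, are constant on $\bar X$.

A Springer isomorphism also respects parabolic subgroups. It turns a unipotent automorphism into a nilpotent element of $\Lie A$, and scaling the latter shows that the automorphism lies in $A^\circ$. Thus each component of $A$ contains an element of finite order prime to $p$. Such an element is \'etale locally conjugate to a constant $t\in T$, and it reduces $E$ to $Z_G(t)$. Let $W_t$ be the stabilizer of $t$. The torus $(T^{W_t})^\circ$ is central in $Z_G(t)$ and lies in every parabolic subgroup containing $t$. It therefore maps to $A^\circ$. It contains $t^{|W_t|}=\prod_{w\in W_t}w(t)$, so $|W|$ kills $\pi_0(A)$. In case (b), $W_t$ acts by signed permutations, so $T^{W_t}$ is a product of copies of $\mathbb G_m$ and $\mu_2$, and $2$ kills $\pi_0(A)$. Since $\bar\tau^m\in\pi_0(A)$, this proves (2).
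\end{proof}

Let $V_\sE$ be the real cocharacter space of the abstract maximal torus of $A^\circ$. It contains $V_G$, and it carries a Weyl group $W_\sE$ and a dominant chamber. Every $\gamma$-component $\bar\gamma$ acts on $V_\sE$ with finite order and preserves the chamber. We call $\bar\gamma$ \emph{elliptic} if
\[
V_\sE^{\bar\gamma}=V_G^\gamma .
\]
Since $\bar\gamma$ fixes the sum of the positive coroots, this forces $A^\circ$ to be solvable.

The \emph{mass} of a groupoid is the sum of $1/|\Aut|$ over its isomorphism classes. A \emph{triple} $(\sE,\bar\tau,\bar\sigma)$ consists of a parabolic bundle, a $\tau$-component and a $\sigma$-component that commute. A morphism of triples is a connected component of the variety of isomorphisms, compatible with $\bar\tau$ and $\bar\sigma$.

\begin{definition}
For $\gamma\in\{\tau,\sigma\}$, let $e_\gamma(\bd)\in[0,\infty]$ be the mass of the groupoid of triples in which $\bar\gamma$ is elliptic.
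\end{definition}

For a given pair $(\sE,\bar\tau)$, the possible $\bar\sigma$ form a torsor under the finite automorphism group of the pair, or the empty set. Hence $e_\tau$ is the number of $\sigma$-stable isomorphism classes of elliptic pairs $(\sE,\bar\tau)$. The same holds with $\tau$ and $\sigma$ exchanged.

By Lang's theorem, the classes of pairs $(\sE,\bar\sigma)$ are the classes of parabolic bundles over $k$, for the quasi-split form of $G$ defined by $\sigma$. The $k$-rank of the automorphism group is $\dim V_\sE^{\bar\sigma}$. So if $G$ is semisimple and $\Gamma$ acts trivially on its root datum, then
\begin{equation}\label{eq:esigma}
e_\sigma(\bd)=|\Ind(G,P)|.
\end{equation}

We will use the following facts about an automorphism $\tau$ of order prime to $p$ of a connected smooth affine group \cite[\S\S7--8]{St}, \cite[\S1]{DM}. It preserves a Borel subgroup and a maximal torus $S$ in it, and $(S^\tau)^\circ$ is then a maximal torus of the fixed subgroup. If the group is reductive, so is the identity component $K$ of the fixed subgroup. In that case $S$ is the centralizer of $(S^\tau)^\circ$, and every $\tau$-stable parabolic subgroup meets $K$ in a parabolic subgroup. In particular, for an equivariant parabolic bundle, the component of $\tau$ is elliptic if and only if $(Z^\tau)^\circ$ is a maximal torus of $A^\tau$. We then call the equivariant bundle \emph{elliptic}.

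\subsection{The Hitchin map}\label{ss:hitchin}

Adding points with $P_y=G$ to $D$ changes neither $e_\tau$ nor $e_\sigma$. By Chebotarev's theorem, every class in $\Pic(X)/2\Pic(X)$ contains infinitely many closed points. So we may assume that
\begin{equation}\label{eq:square}
|D|\ge3\quad\text{and}\quad \sL:=\omega_X(D)\ \text{ is a square in }\Pic(X).
\end{equation}

Let $\fc=\ft/W=\fg/\!\!/G$ and let $\pi:\ft\to\fc$ be the quotient map. We recall some facts from \cite[\S\S1--2]{Ngo}; for very good characteristic see also \cite[\S3]{Ri} and \cite[\S4.2]{BC}. The complement of the regular locus $\fg^{\rm reg}$ has codimension at least $3$. The map $\fg^{\rm reg}\to\fc$ is smooth and has a Kostant section, and the discriminant divisor is reduced. The regular centralizers descend to a smooth affine commutative group scheme $J$ on $\fc$, and $[\fg^{\rm reg}/G]$ is a $J$-gerbe over $\fc$. Away from the singular locus of the discriminant,
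\begin{equation}\label{eq:J}
J=\{u\in(\pi_*T)^W:\ \alpha(u)=1\text{ on the hyperplane }d\alpha=0,\text{ for every root }\alpha\}.
\end{equation}
This last statement reduces to groups of semisimple rank one, where it only needs $p\ne2$; see \cite[2.4.7]{Ngo}.

Let $\sM$ be the stack of Higgs bundles $(E,\varphi)$ on $\bar X$, with $\varphi\in H^0(\ad E\otimes\sL)$, whose residues at all points of $D$ are regular semisimple. Let $h:\sM\to\sA$ be the Hitchin map to the corresponding open subset of the Hitchin base. Each $a\in\sA$ gives a group scheme $J_a$ on the curve. Let $\sA^\diamond\subset\sA$ be the open set of sections transversal to the discriminant. Let $\sM^{\rm reg}$ be the locus where $\varphi$ is everywhere regular. By \eqref{eq:square}, the Kostant section gives a $\Gamma$-equivariant section of $h$. It identifies $\sM^{\rm reg}$ with the Picard stack of $J_a$-torsors, which is smooth over $\sA$.

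\begin{lemma}\label{lem:smooth}
The stack $\sM$ is smooth, and the complement of $\sM^{\rm reg}$ has codimension at least $2$. The substack $h^{-1}(\sA^\diamond)$ is dense and is contained in $\sM^{\rm reg}$.
\end{lemma}

\begin{proof}
Deformations are governed by the complex $C=[\ad E\to\ad E\otimes\sL]$. Let $N$ be an effective divisor of degree at most $2$. The dual of $H^2(C(-N))$ consists of the sections of $\ad E(N-D)$ commuting with $\varphi$. Such a section is nilpotent, because its invariants lie in line bundles of negative degree. It is also generically semisimple, so it is zero.

Thus $\sM$ is smooth, and so are the maps that take the value or the $1$-jet of $(E,\varphi)$ at a given point. Irregular values have codimension at least $3$, and $1$-jets that are not transversal to the discriminant have codimension at least $2$. Letting the point vary gives the assertions on codimension and density. Finally, the discriminant hypersurface in $\fg$ is singular at irregular elements, so transversality implies regularity.
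\end{proof}

\subsection{Generic residues}

The group $\Gamma$ acts on $\mathbf t=(\ft\cap\fg_{\rm der})^D$ and on $W^D$. The cocharacter lattice gives $\mathbf t^\tau$ an $\BF_p$-structure.

\begin{definition}
An element $\lambda=(\lambda_y)\in\mathbf t^\tau$ is \emph{generic} if its image in $\fc^D$ is fixed by $\Gamma$, and no nonzero $\BF_p$-rational linear form on $\mathbf t^\tau$ vanishes on it.
\end{definition}

A generic $\lambda$ has trivial stabilizer in $W^D$. Indeed, it suffices to see that no $w\ne1$ in $W$ fixes $\ft^\tau$ pointwise. This is clear in case (b). In case (a), the group generated by $w$ and $\tau$ has order prime to $p$, so we may check it in characteristic zero, where $\tau$ fixes the sum of the positive coroots.

For generic $\lambda$, let $\sM_\lambda$ be the groupoid of equivariant Higgs bundles on $\bar X$ whose residue at each $y\in D$ is conjugate to $\lambda_y$. For $a\in\sA(\bar k)$, let $\Lambda_a$ be the lattice of cocharacters of $J_a$ defined over $\bar k(X)$.

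\begin{proposition}\label{prop:generic}
Let $\lambda$ be generic.
\begin{enumerate}
\item If $a\in\sA(\bar k)^\Gamma$ has residue $\lambda$, then $\Lambda_a^\tau=X_*(Z^\circ)^\tau$.
\item The bundles underlying objects of $\sM_\lambda$ lie in a bounded family that depends only on $\bar X$, $D$ and $G$.
\item $\sM_\lambda$ has finitely many isomorphism classes.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(E,\varphi)\in\sM_\lambda$. Conjugating $\lambda_y$ to the residue identifies $T$ with the centralizer of the residue. This identification is unique, hence $\tau$-equivariant. By genericity and the residue theorem:
\begin{itemize}
\item[$(*)$] if the $\chi_y$ are primitive $\tau$-invariant characters of $T$, trivial on $Z^\circ$, then no section of $\sL$ has the residues $d\chi_y(\lambda_y)$.
\end{itemize}

(1) Take the Higgs bundle over $a$ given by the Kostant section. If (1) fails, then over the regular semisimple locus the torus $J_a$ has a primitive $\tau$-invariant character $\chi$ trivial on $Z^\circ$. The rational section $d\chi(\varphi)$ of $\sL$ satisfies a monic equation whose coefficients are invariants of $\varphi$. So it is regular, contrary to $(*)$.

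(2) Consider the canonical reduction of $E$ \cite{Beh}, with Levi quotient $M$ and dominant slope $\mu$. It is preserved by $\Gamma$, so the central component of $\mu$ lies in $V_G^\Gamma=0$. Semistable $M$-bundles are bounded up to twisting by $Z(M)^\circ$-bundles \cite{HN}. Hence there is a constant $c$ such that, for each weight $\beta$ of $Z(M)^\circ$ on $\fg$, the associated subquotient of $\ad E$ has all its slopes within $c$ of $\langle\beta,\mu\rangle$.

Suppose that $\langle\alpha,\mu\rangle>c+\deg\sL$ for some $\alpha\in\Delta$. Removing all such $\alpha$ from $\Delta$ defines a proper parabolic subgroup $Q$, and the canonical reduction induces a $\tau$-invariant reduction $E_Q$. The bundle $(\ad E/\ad E_Q)\otimes\sL$ has no sections, so $\varphi$ lies in $\ad E_Q\otimes\sL$. Let $\chi$ be a primitive $\tau$-invariant character of $Q$ trivial on $Z^\circ$. Then $d\chi(\varphi)$ contradicts $(*)$. Thus $\mu$ is bounded, which proves (2).

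(3) By (2), only finitely many Higgs bundles on $\bar X$ occur, since their classes are fixed by Frobenius. The automorphism group $R$ of each one embeds in $T$ by evaluation at a point of $D$, and $X_*(R)\subset\Lambda_a$. So $X_*(R)^\Gamma=0$ by (1). The inflation--restriction sequence now shows that $H^1(\Gamma,R(\bar k))$ is finite. This group classifies the equivariant structures.
\end{proof}

\section{$p$-adic Volumes of Dual Hitchin Systems}\label{sec:volumes}

Fix a generic $\lambda$. Let $\sA_\lambda$ be the set of $a\in\sA(\sO^t)^\Gamma$ whose reduction $\bar a$ has residue $\lambda$. For a groupoid, a superscript $\Gamma$ denotes objects with continuous descent data. For $a\in\sA_\lambda$, the group scheme $J_a$ descends to $X_F$.

\subsection{Extension of invariant points}

The next statement takes the place of properness of the Hitchin map.

\begin{proposition}\label{prop:extend}
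For $a\in\sA_\lambda$, the functor $h^{-1}(a)(\sO^t)^\Gamma\to h^{-1}(a)(F^t)^\Gamma$ is an equivalence.
\end{proposition}

\begin{proof}
We first ignore $\Gamma$. Consider a Higgs bundle over $a$, defined over a sufficiently large finite tame extension of $F$, with ring of integers $\sO'$. On the regular surface $X_{\sO'}$, both $G$-torsors and Higgs fields extend uniquely across closed points \cite[Th\'eor\`eme 6.13]{CS}. By formal gluing, an extension to $X_{\sO'}$ is therefore the same as an extension to the completed local ring $R$ at the generic point of the special fiber.

Over $R$ the section $a$ is regular semisimple. So $J_a$ is a torus, split by an unramified extension with Galois group $W'\subset W$, and Higgs bundles over $a$ are $J_a$-torsors. Given a torsor over the fraction field of $R$, take its points over the maximal unramified extension, modulo the integral points of $J_a$. They form a Galois-equivariant torsor under $X_*(T)$, whose fixed points are the extensions to $R$.

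The obstruction to extending thus lies in $H^1(W',X_*(T))$. This group has order prime to $p$: this is clear in case (a), and in case (b) it is killed by $2$, by Shapiro's lemma. Enlarging $\sO'$ multiplies the obstruction by the ramification index, so a tame extension kills it. The value group of $F^t$ is $\BZ_{(p)}$. It follows that the extensions over $\sO^t$ form a torsor under $\Lambda=\Lambda_{\bar a}\otimes\BZ_{(p)}$.

For an object with descent data, $\Gamma$ acts on this torsor. Inertia has no higher cohomology on $\Lambda$. By Proposition \ref{prop:generic}, $\Lambda^\tau=X_*(Z^\circ)^\tau\otimes\BZ_{(p)}$. On this module $\sigma$ has order prime to $p$ and no invariants, so $\sigma-1$ is invertible. Hence $H^0(\Gamma,\Lambda)=H^1(\Gamma,\Lambda)=0$, and there is exactly one invariant extension.
\end{proof}

\subsection{Volumes and point counting}

Let $Y$ be a smooth algebraic space over $\bar k$ with a continuous semilinear action of $\Gamma$, and let $y$ be a fixed point. The tangent space has a $\sigma$-fixed basis $v_i$ such that the vectors $\varpi^{c_i}v_i$ are $\Gamma$-invariant, with $0<c_i\le1$. Put $\wt(T_yY)=\sum c_i$. This number depends only on the action of $\tau$, and extends additively to virtual representations.

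Since $\tau$ has order prime to $p$, there are equivariant formal coordinates at $y$. They identify the points of $Y(\sO^t)^\Gamma$ reducing to $y$ with the ball $\bigoplus k[\![\varpi]\!]\,\varpi^{c_i}v_i$. The absolute value of a local generator of the canonical bundle of $Y$ defines a measure, which does not depend on the generator. The ball has volume $q^{-\wt(T_yY)}$. This is the usual orbifold computation \cite{DeL,GWZb}.

For an equivariant $G$-bundle $E$, let $\fa=(\ad E)^\tau$, viewed as a vector bundle on $X$. Let $\wt(E)$ be the weight of the virtual representation $R\Gamma(\ad E\otimes\sL)-R\Gamma(\ad E)$. The form $\kappa$ pairs the eigenbundles of $\tau$ with inverse eigenvalues, so Riemann--Roch gives
\begin{equation}\label{eq:wt}
\wt(E)=\tfrac12\deg\sL\,(\dim G+\rk\fa).
\end{equation}
Define the finite sum
\[
\Vol(\bd,\lambda)=\sum_{(E,\varphi)\in\sM_\lambda/\cong}\frac{q^{-\wt(E)}}{|\Aut(E,\varphi)^\Gamma|}.
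\]

Since $\sA$ is open in an affine space, we can choose generators $\eta$ of its canonical bundle and $\omega$ of the line bundle $\det R\Gamma(\bar X,\Lie J_a)$.

Suppose that the generic point of $a\in\sA_\lambda$ lies in $\sA^\diamond$. The cameral curve of $a$ is smooth, and it is geometrically connected because $\deg\sL>0$. So the stack of $J_a$-torsors on $X_F$ has the smooth automorphism group $Z$, in its twisted form over $F$. The groups $H^0(X_F,J_a)$ and $H^1(X_F,J_a)$ are $F$-analytic, and $|\omega|$ determines the ratio of their Haar measures.

\begin{proposition}\label{prop:fubini}
These two groups are compact, and
\[
\Vol(\bd,\lambda)=\int_{\sA_\lambda\cap\sA^\diamond(F^t)}\frac{\vol H^1(X_F,J_a)}{\vol H^0(X_F,J_a)}\,|\eta| .
\]
\end{proposition}

\begin{proof}
Write $\sM=[Y/G^D]$, where the smooth algebraic space $Y$ classifies Higgs bundles with a trivialization of $E$ along $D$. Equivariant coordinates show that invariant points of smooth schemes lift from $\bar k$ to $\sO^t$. Hence $H^1(\Gamma,G^D(\sO^t))=H^1(\Gamma,G^D(\bar k))$.

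For a cocycle $c$ with values in $G^D(\bar k)$, let $Y_c\subset Y(\sO^t)$ and $G_c\subset G^D(\sO^t)$ be the fixed points of the action twisted by $c$. In $Y_c$ we keep only the points whose reduction has residue $\lambda$. The part of $\sM(\sO^t)^\Gamma$ over $\sA_\lambda$ is then $\coprod_c[Y_c/G_c]$. By Proposition \ref{prop:generic}(3), $\coprod Y_c$ is a finite union of balls. Applying the formula for the volume of a ball to $Y$ and to $G^D$ gives
\[
\sum_c\vol(Y_c)/\vol(G_c)=\Vol(\bd,\lambda).
\]

On the other hand, $\eta$ and $\omega$ give a generator of the canonical bundle of $\sM^{\rm reg}$ that is translation invariant along the fibers. By Lemma \ref{lem:smooth} it extends to a generator on $\sM$, so it computes our measure. By the same lemma, the points that do not lie generically over $\sA^\diamond$ form a null set. For each remaining $a$, Proposition \ref{prop:extend} identifies the fiber of $\coprod[Y_c/G_c]$ with the groupoid of $J_a$-torsors on $X_F$. Its isomorphism classes and its stabilizers are therefore compact, and Fubini's theorem gives the formula.
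\end{proof}

\subsection{Arithmetic duality of the fibers}

The form on $X_*(T)$ gives an isogeny $T\to T^\vee$ of degree prime to $p$. Its differential identifies the spaces $\ft$, the Hitchin bases, the cameral curves and the generic residues of $\bd$ and $\bd^\vee$. We write $J^\vee$ for the regular centralizer of $G^\vee$.

By \eqref{eq:J}, twice this isogeny induces a homomorphism $\rho:J\to J^\vee$ outside a subset of codimension $2$ in $\fc$. It extends over $\fc$, since both group schemes are smooth and affine. There is likewise a homomorphism in the opposite direction, such that both composites are multiplication by an integer prime to $p$. So $\rho$ is an isomorphism on Lie algebras, and we use the same $\eta$ and $\omega$ on both sides.

\begin{theorem}\label{thm:vol}
For every generic $\lambda$, we have $\Vol(\bd,\lambda)=\Vol(\bd^\vee,\lambda)$.
\end{theorem}

\begin{proof}
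We compare the integrands in Proposition \ref{prop:fubini}. Fix $a$ and omit it from the notation. A compact commutative $F$-analytic group is the product of a pro-$p$ group and a finite group of order prime to $p$. The map $\rho$ is an isomorphism on the pro-$p$ parts and preserves the measures. So it suffices to prove, for each prime $\ell\ne p$, that
\begin{equation}\label{eq:lpart}
\frac{|H^1(X_F,J)_\ell|}{|H^0(X_F,J)_\ell|}=\frac{|H^1(X_F,J^\vee)_\ell|}{|H^0(X_F,J^\vee)_\ell|},
\end{equation}
where the subscript denotes the $\ell$-primary part.

The complexes $[J\xrightarrow{\ell^n}J]$, placed in degrees $0$ and $1$, define an object $\sK$ of $D^b_c(X_F,\BZ_\ell)$. Define $\sK^\vee$ in the same way from $J^\vee$. We claim that
\begin{equation}\label{eq:verdier}
\sK^\vee\cong R\mathcal Hom(\sK,\BZ_\ell(2)).
\end{equation}
Let $j$ be the inclusion of the complement of the discriminant divisor of $a$, which is \'etale over $F$. The sheaf $\BL=j^*\sK$ is the Tate module of the torus $j^*J$. Since $j^*J^\vee$ is the dual torus, \eqref{eq:verdier} holds on this open set.

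Consider a geometric point of the discriminant, where the local monodromy is the reflection $s$ in a root $\alpha$. By \eqref{eq:J}, we have $\mathcal H^0\sK=j_*\BL$, and the stalk of $\mathcal H^1\sK$ is $\pi_0(\ker\alpha)\otimes\BZ_\ell$. If $\alpha$ is primitive in $X^*(T)$, then $\sK=j_*\BL$ near this point.

If $\alpha^\vee$ is primitive, then $\ker\alpha=T^s$. The points of $J$ over the strictly henselian local ring then form the maximal bounded subgroup of its points over the fraction field, and the quotient is torsion-free. By Kummer theory, $\mathcal H^1\sK$ injects into $R^1j_*\BL$. Its image is the whole torsion subsheaf, because the cokernels of $1-s$ on $X^*(T)$ and on $X_*(T)$ have torsion of the same order. So in this case $\sK$ is the fiber of
\[
Rj_*\BL\longrightarrow(R^1j_*\BL/\text{torsion})[-1].
\]
Verdier duality exchanges these two extensions of a local system \cite[3.3]{BBD}. Since $\langle\alpha,\alpha^\vee\rangle=2$, at least one of $\alpha$ and $\alpha^\vee$ is primitive, and their roles are exchanged for $G^\vee$. This proves \eqref{eq:verdier}.

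Put $M^i=H^i(X_F,\sK)$ and $\check M^i=H^i(X_F,\sK^\vee)$. These are finitely generated $\BZ_\ell$-modules, zero unless $0\le i\le4$. By compactness and the Kummer sequence, $M^0=0$, $M^1=H^0(X_F,J)_\ell$, and the torsion of $M^2$ is $H^1(X_F,J)_\ell$. The same holds for $\check M^i$.

By \eqref{eq:verdier}, Poincar\'e duality and local Tate duality, $M^i$ and $\check M^{4-i}$ have the same rank, and the torsion subgroups of $M^i$ and $\check M^{5-i}$ are dual. Hence $M^3$ and $M^4$ are finite. The alternating sum of the ranks vanishes by Tate's Euler characteristic formula, so $M^2$ is finite too. Therefore
\[
\chi(\sK):=\prod_i|M^i|^{(-1)^i}=\frac{|M^2|/|M^1|}{|\check M^2|/|\check M^1|}=\chi(\sK^\vee)^{-1}.
\]
The cone of $\rho:\sK\to\sK^\vee$ has finite geometric cohomology, so Tate's formula also gives $\chi(\sK)=\chi(\sK^\vee)$. Thus $\chi(\sK)=1$, which is \eqref{eq:lpart}.
\end{proof}

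\section{Mirror Symmetry for Indecomposable Bundles}\label{sec:mirror}

\subsection{Counting Higgs fields}

In this subsection a Lie algebra over $k$ is identified with its set of $k$-points. A subalgebra is \emph{toral} if it is commutative, stable under $p$-th powers, and consists of semisimple elements.

Let $H$ be a connected smooth affine $k$-group with Lie algebra $\fh$, and let $\fz$ be the Lie algebra of a central torus. Consider the poset of toral subalgebras $\fs$ with $\fz\subset\fs\subset\fh$. Let $\mu(\fs)=\mu(\fz,\fs)$ be its M\"obius function, and let $\nu(\fs)$ be the number of nilpotent elements of $\fh$ commuting with $\fs$.

\begin{lemma}\label{lem:mobius}
The number $|\fz|\sum_\fs\mu(\fs)\nu(\fs)$ equals $|\fh|$ if the absolute rank of $H$ is $\dim\fz$. Otherwise it is zero.
\end{lemma}

\begin{proof}
Let $r$ be the rank of $H$ and $c$ the dimension of a Cartan subgroup. The connected centralizer $H_\fs$ has Lie algebra $\fh^\fs$. Its maximal tori are the maximal tori $S$ of $H$ with $\fs\subset\Lie S$ \cite[9.1, 11.8]{Bo}. Steinberg's theorem \cite[\S14]{St}, applied to the reductive quotient, shows that $q^{\dim H_\fs-c}$ of them are rational.

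Counting pairs $(s,S)$ with $s\in\Lie S$ gives $\sum_sq^{\dim H_s-r}=q^{\dim H}$, where $s$ runs over the semisimple elements. Comparing with the Jordan decomposition, and using induction on $\dim H$, we see that $\fh$ has $q^{\dim H-r}$ nilpotent elements. Applied to $H_\fs$, this gives $\nu(\fs)=q^{c-r}\#\{S:\fs\subset\Lie S\}$. Hence
\[
\sum_\fs\mu(\fs)\nu(\fs)=q^{c-r}\sum_S\ \sum_{\fz\subset\fs\subset\Lie S}\mu(\fs).
\]
The inner sum is $1$ if $\Lie S=\fz$ and $0$ otherwise.
\end{proof}

We also need two facts about Green functions. Let $K$ be a connected reductive $k$-group with $N$ positive roots and a nondegenerate invariant form on $\fk=\Lie K$. In our application, either $p$ is very good for $K$, or $K_{\bar k}$ is a product of general linear, symplectic and special orthogonal groups. We may also assume that $q$ is large. Put $\epsilon_K=(-1)^{\rk_kK}$. Write $\sQ^K_S$ for the Green function of a rational maximal torus $S$, viewed as a function on nilpotent elements. Fix a nontrivial additive character $\psi$ of $k$.

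First, let $O\subset\fk$ be a regular semisimple $K(k)$-orbit, and let $S_v$ be the centralizer of $v\in O$. For an element with Jordan decomposition $s+n$, the Springer--Kazhdan formula says that
\begin{equation}\label{eq:springer}
\sum_{v\in O}\epsilon_{S_v}\psi\langle v,s+n\rangle
=\epsilon_Kq^{N}\sum_{v\in O,\ s\in\Lie S_v}\psi\langle v,s\rangle\,
\frac{|S_v(k)|}{|K_s(k)|}\,\sQ^{K_s}_{S_v}(n);
\end{equation}
see \cite{Sp76}, \cite[Chapter 7]{Le} and \cite[Appendix A]{KV}. Second, let $R$ run over a conjugacy class of rational parabolic subgroups of $K$. Then
\begin{equation}\label{eq:green}
\sum_R\sum_{S\subset R}\frac{|S(k)|}{|K(k)|}\,\sQ^K_S(n)=\#\{R:n\in\Lie R\},
\end{equation}
where $S$ runs over the rational maximal tori of $R$. This is the expansion of the permutation character on $K(k)/R(k)$ in Deligne--Lusztig characters \cite{DL}, evaluated at unipotent elements.

Return to the datum $\bd$. Let $W_y\subset W$ be the Weyl group of $P_y$, and put $\Omega=(\prod_{y\in D}W_y)^\tau$. For $w\in\Omega$, the map $w\sigma$ defines a $k$-structure on $\mathbf t^\tau$. Each $\BF_p$-rational hyperplane meets its $k$-points in a proper subspace. So, for $q>p^{\dim\mathbf t}$, we can choose generic elements $\lambda_w$ with $w\sigma(\lambda_w)=\lambda_w$. Let $\epsilon(w)=(-1)^d$, where $d$ is the rank of the sublattice of $X_*(T)^D$ fixed by $\tau$ and $w\sigma$.

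For an equivariant $G$-bundle $E$, let $N_w(E)$ be the number of invariant Higgs fields on $E$ with residue conjugate to $\lambda_w$. For a $\Gamma$-fixed collection of flags $f$, put $H_f=\Aut(E,f)^\tau$ and $\fh_f=\Lie H_f$.

\begin{proposition}\label{prop:count}
Let $q$ be sufficiently large. There is a constant $C\ne0$, the same for $\bd$ and $\bd^\vee$, such that for every equivariant $G$-bundle $E$,
\[
q^{-\wt(E)}\frac1{|\Omega|}\sum_{w\in\Omega}\epsilon(w)N_w(E)=C\sum_{f:\ (E,f)\ \rm elliptic}|\fh_f| .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: residues.} Let $K$ be the identity component of the fixed points of $\tau$ in $\prod_{y\in D}\Aut(E_y)$. It is a reductive $k$-group of rank $r|D|$, where $r=\dim T^\tau$. Its Lie algebra $\fk=H^0(D,\fa)$ carries the form $\sum_y\kappa$, and it has $N=\frac12|D|(\rk\fa-r)$ positive roots. Put $\fh=H^0(X,\fa)$ and $\fz=\Lie Z^\tau$.

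By Serre duality, $v\in\fk$ is the residue of an invariant Higgs field if and only if it is orthogonal to $\fh$. There are then $q^{h^1(\fa)}$ such fields. Let $O_w\subset\fk$ be the set of elements conjugate to $\lambda_w$. Since $\deg\fa=0$,
\begin{equation}\label{eq:Nw}
N_w(E)=q^{(g-1)\rk\fa}\sum_{\xi\in\fh}\ \sum_{v\in O_w}\psi\langle v,\xi\rangle .
\end{equation}

Let $\sY$ be the variety of pairs consisting of a Borel subgroup of $\prod\Aut(E_y)$ and a maximal torus in it. Each $z\in\sY$ gives an isomorphism $\iota_z$ from $T^D$ to its torus, and $W^D$ acts freely on $\sY$ with $\iota_{zw}=\iota_z\circ w$. The map $z\mapsto v_z=d\iota_z(\lambda_w)$ is a bijection onto $O_w$ from
\[
\sY_w=\{z\in\sY^\tau:\sigma z=zw\}.
\]
The centralizer $S_z$ of $v_z$ in $K$ is a rational maximal torus, with $\epsilon_{S_z}=\epsilon(w)$. The Borel subgroup of $z$ determines a collection of flags $f_z$ of type $(P_y)$. It is $\Gamma$-fixed, because $w\in\Omega$.

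Consider the pairs $(f,S)$, where $f$ is $\Gamma$-fixed and $S$ is a rational maximal torus of $K$ fixing $f$. The centralizer of $S$ in $\prod\Aut(E_y)$ is a maximal torus. The $\tau$-stable Borel subgroups that contain it and fix $f$ form an $\Omega$-torsor. Therefore the map $z\mapsto(f_z,S_z)$ from $\coprod_w\sY_w$ to these pairs has all its fibers of size $|\Omega|$.

\emph{Step 2: the sum over $\fh$.} Put
\[
\Phi(\xi)=\frac{\epsilon_Kq^{-N}}{|\Omega|}\sum_w\epsilon(w)\sum_{v\in O_w}\psi\langle v,\xi\rangle .
\]
By \eqref{eq:springer},
\begin{equation}\label{eq:Phi}
\Phi(s+n)=\frac1{|\Omega|}\sum_{z:\ s\in\Lie S_z}\psi\langle v_z,s\rangle\,\frac{|S_z(k)|}{|K_s(k)|}\,\sQ_{S_z}^{K_s}(n).
\end{equation}
For semisimple $s\in\fh$, let $[s]$ be the smallest toral subalgebra containing $s$ and $\fz$. Apart from $\psi\langle v_z,s\rangle$, everything on the right of \eqref{eq:Phi} depends on $s$ only through $[s]$.

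Let $\fs\supsetneq\fz$ be a toral subalgebra of $\fh$ that maps into $\Lie S_z$. Over $\bar k$ it is spanned by elements with $x^{[p]}=x$; choose one outside $\fz$. By Lemma \ref{lem:aut}, its derived component is nonzero along $D$. Under $d\iota_z^{-1}$ this component becomes a nonzero $\BF_p$-rational vector of $\mathbf t^\tau$. So genericity implies that $\langle v_z,\cdot\rangle$ is nonzero on $\fs$. It is zero on $\fz$. M\"obius inversion now gives, for every $\fs\supset\fz$ mapping into $\Lie S_z$,
\begin{equation}\label{eq:charsum}
\sum_{[s]=\fs}\psi\langle v_z,s\rangle=|\fz|\,\mu(\fs).
\end{equation}

This value does not depend on $z$. After summing \eqref{eq:Phi} over $[s]=\fs$, we can therefore replace the average over $z$ by a sum over the pairs $(f,S)$. Apply \eqref{eq:green} to each $K_s(k)$-orbit of flags $f$ with $s\in\fh_f$. For every nilpotent $n\in\fh$ commuting with $\fs$, we get
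\[
\sum_{[s]=\fs}\Phi(s+n)=|\fz|\,\mu(\fs)\,\#\{f:\ \fs\subset\fh_f,\ n\in\fh_f\}.
\]
This also holds if $\fs$ is not of the form $[s]$. Indeed, if such an $\fs$ lies in some $\fh_f$, then it maps into some $\Lie S_z$, and \eqref{eq:charsum} gives $\mu(\fs)=0$. Summing over $\fs$ and $n$, and applying Lemma \ref{lem:mobius} to each $H_f^\circ$, we obtain
\begin{equation}\label{eq:sumPhi}
\sum_{\xi\in\fh}\Phi(\xi)=\sum_{f:\ (E,f)\ \rm elliptic}|\fh_f|.
\end{equation}

\emph{Step 3: the constant.} By \eqref{eq:wt}, \eqref{eq:Nw} and \eqref{eq:sumPhi}, the proposition holds with
\[
C=\epsilon_K\,q^{N+(g-1)\rk\fa-\wt(E)}=\epsilon_K\,q^{-(\deg\sL\dim G+r|D|)/2}.
\]
It remains to compute $\epsilon_K$. The connected fixed points of $\tau$ in the group scheme of automorphisms of $E$ form a reductive group scheme of rank $r$ over $X$. Let $\delta:\pi_1(X)\to\{\pm1\}$ be the determinant of the action on the character lattice of its abstract maximal torus. Reductive groups over finite fields are quasi-split, so
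\[
\epsilon_K=\prod_{x\in D/\sigma}(-1)^r\delta({\rm Frob}_x).
\]
By class field theory, $\delta$ is a character of $\Pic(X)$. The class $\omega_X$ is a square \cite[XIII, \S12]{We}, so $\sO_X(D)$ is a square by \eqref{eq:square}. Hence $\epsilon_K=(-1)^{r|D/\sigma|}$. This is independent of $E$ and is the same for $\bd^\vee$.
\end{proof}

\subsection{Duality for elliptic pairs}

\begin{lemma}\label{lem:lift}
Fix a triple in which $\bar\tau$ is elliptic. Sum $|\Lie H|/|H(k)|$ over the equivariant parabolic bundles that induce it, where $H=\Aut(\sE)^\tau$. The result is the mass of the triple multiplied by
\[
\frac{\det(1-\sigma\mid V_G^\tau)}{\det(1-q^{-1}\sigma\mid V_G^\tau)} .
\]
This factor is positive and is the same for $\bd$ and $\bd^\vee$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:aut}(2), a triple is the same as a continuous action of $\Gamma$ on $\sE$ modulo $A^\circ$. We count the lifts to actual actions, up to conjugation by $A^\circ$. This group is solvable. Let $U$ be its unipotent radical and $S=A^\circ/U$. By ellipticity, $X_*(S)^\tau\otimes\BR=V_G^\tau$.

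The first cohomology of inertia with values in $S(\bar k)$ is $X_*(S_\tau)\otimes\BZ_{(p)}/\BZ$, where $S_\tau$ is the torus of coinvariants. On this group $\sigma-1$ is surjective, with kernel of order $\det(1-\sigma\mid V_G^\tau)$. The Hochschild--Serre spectral sequence and Lang's theorem give $H^2(\Gamma,S(\bar k))=0$ and
\[
\frac{|H^1(\Gamma,S(\bar k))|}{|H^0(\Gamma,S(\bar k))|}
=\frac{\det(1-\sigma\mid V_G^\tau)}{|(S^\tau)^\circ(k)|}
=\frac{\det(1-\sigma\mid V_G^\tau)}{\det(q-\sigma\mid V_G^\tau)}.
\]
So the action lifts modulo $U$, and this number is the mass of the lifts.

The group $U$ has a characteristic filtration with connected commutative quotients. These have no higher $\Gamma$-cohomology, by tameness and Lang's theorem. Hence each lift modulo $U$ comes from an action, which is unique up to conjugacy and has stabilizer of order $q^{\dim U^\tau}$ in $U$. Finally, $|\Lie H|=q^{\dim U^\tau+\dim V_G^\tau}$.
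\end{proof}

\begin{theorem}\label{thm:etau}
For every datum, $e_\tau(\bd)$ is finite and $e_\tau(\bd)=e_\tau(\bd^\vee)$.
\end{theorem}

\begin{proof}
Arrange \eqref{eq:square}, and suppose first that $q$ is large. Divide the identity of Proposition \ref{prop:count} by $|\Aut(E)^\Gamma|$ and sum over $E$. With Lemma \ref{lem:lift}, this gives
\[
\frac1{|\Omega|}\sum_{w\in\Omega}\epsilon(w)\Vol(\bd,\lambda_w)=C'\,e_\tau(\bd),
\]
where $C'\ne0$ is the same for $\bd^\vee$. The assertion follows from Theorem \ref{thm:vol}.

In general, let $\bd_n$ be the base change of $\bd$ to $\BF_{q^n}$. We take $n\equiv1$ modulo the order of $\sigma$ on $D$ and on the root datum, so that $\bd_n$ is again a datum. The theorem holds for $\bd_n$ when $n$ is large.

Any elliptic pair counted by some $e_\tau(\bd_n)$ is also counted for arbitrarily large such $n$. By Lemma \ref{lem:lift} and Proposition \ref{prop:count}, its underlying bundle then carries an invariant Higgs field with generic residue. So it lies in the fixed bounded family of Proposition \ref{prop:generic}(2).

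Stratify this family so that the components of the schemes of $\tau$-automorphisms form finite \'etale covers. The elliptic pairs then form a constructible subset of a stack of finite type over $k$, which we stratify further into gerbes over algebraic spaces. The number $e_\tau(\bd_n)$ is the number of $\BF_{q^n}$-points of these spaces. By the trace formula,
\[
e_\tau(\bd_n)-e_\tau(\bd_n^\vee)=\sum_i c_i\beta_i^n
\]
for finitely many $\beta_i\ne0$. This vanishes for all large $n$ in an arithmetic progression containing $1$, hence also for $n=1$.
\end{proof}

\subsection{Exchanging inertia and Frobenius}

In this subsection $\bd$ is of type (a). We begin with a lemma on reflection groups.

Let $W'$ be a finite reflection group on a Euclidean space $V$, and let $\gamma$ be an isometry of finite order preserving a chamber. Let $p(W',\gamma,V)$ be the proportion of $w\in W'$ with $V^{w\gamma}=0$. Recall that $W'^\gamma$ is a reflection group on $V^\gamma$, whose chamber is the set of fixed points of the chamber of $W'$ \cite[\S1]{St}.

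\begin{lemma}\label{lem:weyl}
We have $p(W',\gamma,V)=p(W'^\gamma,1,V^\gamma)$.
\end{lemma}

\begin{proof}
If $W'$ and $\gamma$ have a common nonzero fixed vector, both sides vanish. Otherwise we may assume that the roots span $V$. For a $\gamma$-stable set $I$ of simple roots, let $p_I$ be the proportion attached to $W'_I$ and $\gamma$ on the span of $I$. Let $C_I$ be the set of $\gamma$-fixed dominant vectors with stabilizer $W'_I$, and let $\omega_I$ be the Gaussian probability measure of $C_I$ in its linear span.

Give each $V^{w\gamma}$ its Gaussian measure. The set of pairs $(w,v)$ with $v\in V^{w\gamma}$ then has measure $|W'|$. If $v$ is dominant, then $w\gamma v=v$ forces $v\in C_I$ and $w\in W'_I$ for some $I$. The set $C_I$ has positive measure in $V^{w\gamma}$ exactly when $w\gamma$ has no nonzero fixed vector in the span of $I$. Each $v\in C_I$ has $|W'|/|W'_I|$ conjugates. Hence $\sum_Ip_I\omega_I=1$.

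The same argument for $W'^\gamma$ gives the same relation, with the same numbers $\omega_I$. For the full set of simple roots $\omega_I=1$, so the lemma follows by induction on the rank.
\end{proof}

For $\Theta\subset\Delta$, let $L_\Theta$ be the standard Levi subgroup. The fixed locus of $Z(L_\Theta)^\circ$ in $G/P_y$ is a disjoint union of flag varieties of $L_\Theta$, indexed by $W_\Theta\backslash W/W_y$. If $d$ is the minimal representative of a double coset, the corresponding standard parabolic subgroup of $L_\Theta$ has Weyl group $W_\Theta\cap dW_yd^{-1}$.

\begin{definition}
A \emph{Levi type} $t$ consists of a subset $\Theta\subset\Delta$, double cosets $d_y\in W_\Theta\backslash W/W_y$ for $y\in D$, and commuting elements $w_\tau\tau$ and $w_\sigma\sigma$ of $W\rtimes\BZ^2$ that preserve $\Theta$ and the family $(d_y)$. Here $\BZ^2$ has basis $\tau,\sigma$. An isomorphism of Levi types is an element of $W$ carrying one collection to the other.
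\end{definition}

A Levi type defines a new action of $\Gamma$ on the based root datum of $L=L_\Theta$, through $w_\tau\tau$ and $w_\sigma\sigma$, together with parabolic types for $L$. For $\gamma\in\{\tau,\sigma\}$, we call $t$ \emph{$\gamma$-split} if, for this action, $V_L^\Gamma=0$ and $L$ is the centralizer of $V_L^\gamma$ in $G$.

Such a type gives a datum $\bd_t$ of type (a). Indeed, the invariant form is inherited, and $W_\Theta\rtimes\langle w_\tau\tau\rangle$ acts on the root datum through a subgroup of a group of order $m|W|$. Levi types are defined in terms of the Weyl group, so they are the same for $\bd$ and $\bd^\vee$, and $(\bd_t)^\vee=(\bd^\vee)_t$.

\begin{proposition}\label{prop:exchange}
With both sums taken over isomorphism classes of Levi types,
\[
\sum_{t\ \tau\text{\rm-split}}\frac{e_\tau(\bd_t)}{|\Aut t|}=\sum_{t\ \sigma\text{\rm-split}}\frac{e_\sigma(\bd_t)}{|\Aut t|}.
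\]
\end{proposition}

\begin{proof}
In every groupoid below, morphisms are connected components of varieties of isomorphisms. Write $\{\gamma,\gamma'\}=\{\tau,\sigma\}$.

\emph{Step 1: a symmetric mass.} Consider tuples $(\sE,S,\dot\tau,\dot\sigma)$, where $S$ is a maximal torus of $\Aut(\sE)$, and $\dot\tau,\dot\sigma$ are commuting components of $\tau$- and $\sigma$-automorphisms of the pair $(\sE,S)$. Put $V=X_*(S)\otimes\BR$. Let $\mathcal S_\gamma$ be the groupoid of tuples in which $\dot\gamma$ fixes a $W_\sE$-regular vector and $V^{\dot\tau,\dot\sigma}=0$.

Fix a triple $(\sE,\bar\tau,\bar\sigma)$, a torus $S$ and a chamber. The tuples above this triple are the commuting pairs $(w\bar\gamma,w'\bar\gamma')$ with $w,w'\in W_\sE$, up to conjugation by $W_\sE$. The element $w\bar\gamma$ fixes a regular vector exactly when it preserves a chamber, that is, when it is conjugate to $\bar\gamma$. Taking $w=1$, we need $w'\in W_\sE^{\bar\gamma}$, and the remaining conjugations are by $W_\sE^{\bar\gamma}$. So the fiber of $\mathcal S_\gamma$ over the triple has mass
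\[
p(W_\sE^{\bar\gamma},\bar\gamma',V_\sE^{\bar\gamma})
=p(W_\sE^{\bar\tau,\bar\sigma},1,V_\sE^{\bar\tau,\bar\sigma}),
\]
by Lemma \ref{lem:weyl}. Hence $\mathcal S_\tau$ and $\mathcal S_\sigma$ have the same mass.

\emph{Step 2: reduction to Levi subgroups.} By a \emph{splitting} of $\sE$ we mean the centralizer, in the group scheme of automorphisms of $E$, of a subtorus of $\Aut(\sE)$. A general cocharacter of the subtorus is locally conjugate to a dominant cocharacter of $T$. It therefore reduces $\sE$ to a parabolic $L_\Theta$-bundle $\sE_L$, with some double cosets $(d_y)$. Two reductions give the same splitting exactly when they differ by the Tits lift $n(w)$ of an element $w\in W$ with $w\Theta=\Theta'$, and this $w$ is unique.

The Tits lifts are compatible with $\Gamma$. Conjugation by $n(w)$ is the pinned isomorphism $L_\Theta\to L_{\Theta'}$ \cite[9.3.5]{Sp98}. If also $w'\Theta''=\Theta$, then by \cite[Lemma 2.1.A]{LS},
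\[
n(w)n(w')=\beta(-1)\,n(ww'),\qquad
\beta=\sum_{\alpha>0,\ w^{-1}\alpha<0,\ (ww')^{-1}\alpha>0}\alpha^\vee .
\]
The roots in this sum lie outside $L_{\Theta'}$ and form a $W_{\Theta'}$-stable set. So $\beta(-1)$ lies in the \emph{connected} center of $L_{\Theta'}$, and it acts trivially on components of isomorphisms.

Consequently the Levi groups are glued to one another by their pinned isomorphisms, with no cocycle. The groupoid of parabolic bundles with a splitting, and with commuting $\tau$- and $\sigma$-components preserving it, thus maps to the groupoid of Levi types. Its fiber over $t$ is the groupoid of triples for $L_\Theta$, with the action and the parabolic types defined by $t$.

\emph{Step 3: identification of $\mathcal S_\gamma$.} Given an object of $\mathcal S_\gamma$, take the splitting defined by $V^{\dot\gamma}$. Then $V^{\dot\gamma}\subset V_L\subset V$, so $V_L^\gamma=V^{\dot\gamma}$ and the type is $\gamma$-split. Since $V^{\dot\gamma}$ contains a regular vector, $\Aut(\sE_L)^\circ$ is solvable with maximal torus $S$. Hence the $\gamma$-component of $\sE_L$ is elliptic.

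Conversely, start from a $\gamma$-split type and a triple on $\sE_L$ whose $\gamma$-component is elliptic. Then $\Aut(\sE_L)^\circ$ is solvable. Its maximal tori are conjugate and have connected normalizers, so choosing one of them, $S$, does not change the groupoid. The torus $S$ is maximal in $\Aut(\sE)$. The space $V^{\dot\gamma}=V_L^\gamma$ has solvable connected centralizer in $\Aut(\sE)$, so it contains a regular vector. We obtain an object of $\mathcal S_\gamma$.

These constructions are inverse to each other. So the mass of $\mathcal S_\gamma$ is the sum of $e_\gamma(\bd_t)/|\Aut t|$ over the $\gamma$-split types, and Step 1 completes the proof.
\end{proof}

\subsection{Main theorems}

\begin{theorem}\label{thm:main}
For every datum of type {\rm(a)}, $e_\sigma(\bd)$ is finite and $e_\sigma(\bd)=e_\sigma(\bd^\vee)$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:etau}, the left side of Proposition \ref{prop:exchange} is finite and is the same for $\bd$ and $\bd^\vee$. On the right there is a single type with $\Theta=\Delta$, and it contributes $e_\sigma(\bd)$. All other terms come from proper Levi subgroups. The theorem follows by induction on the semisimple rank.
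\end{proof}

For general $\bd$, this compares the indecomposable parabolic bundles of two dual quasi-split groups whose classes are fixed by a pinned automorphism.

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume $G\ne1$. Then $|W|$ is even, so $q$ is odd. Let $\Gamma$ act trivially on the root datum. Take the minimal even $W$-invariant form on each irreducible factor of the coroot lattice, and multiply their sum by $|\pi_1(G)|^2$. This is an integral form on $X_*(T)$, and every prime factor of its discriminant divides $|W|$. So we have a datum of type (a). Apply Theorem \ref{thm:main} and \eqref{eq:esigma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We use the Krull--Schmidt theory of bilinear forms \cite{QSS}. Over $\bar k$, a self-dual indecomposable vector bundle is either orthogonal or symplectic, and not both. An indecomposable bundle on $X$ is the sum over a Frobenius orbit of indecomposable bundles on $\bar X$. By Lang's theorem, $o_n$ and $s_n$ are therefore the numbers of orbits of total rank $n$ that consist of orthogonal, respectively symplectic, bundles.

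An orthogonal or symplectic bundle on $\bar X$ is determined by its underlying vector bundle. Modulo its unipotent radical, its automorphism group is a product of three kinds of factors. A summand of the same type and of multiplicity $j$ gives $\mathrm O_j$. One of the opposite type gives $\Sp_j$. A pair of non-isomorphic dual summands gives $\GL_j$.

A component of this product is elliptic exactly when only the groups $\mathrm O_1$ and $\mathrm O_2$ occur, and the component is nontrivial in each $\mathrm O_2$. So, in the count of Frobenius-stable elliptic pairs, an orbit of total rank $n$ contributes the factor $1+2t^n+t^{2n}$. The generating series for orthogonal and symplectic bundles are thus
\[
O(t)=\prod_n(1+t^n)^{2o_n},\qquad S(t)=\prod_n(1+t^n)^{2s_n}.
\]
We have $\mathrm O_{2n+1}=\SO_{2n+1}\times\{\pm1\}$, and the second factor contributes $2o_1$ pairs. Hence
\[
\tfrac12\bigl(O(t)-O(-t)\bigr)=2o_1\sum_{n\ge0}e_\tau(\SO_{2n+1})\,t^{2n+1},\qquad
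S(t)=\sum_{n\ge0}e_\tau(\Sp_{2n})\,t^{2n}.
\]
Now \eqref{eq:jacobi} is Theorem \ref{thm:etau} in case (b).

For the last assertion, apply the same theory over $k$. A bundle with a form is indecomposable exactly when all its multiplicity spaces are anisotropic. Over a finite field, anisotropic quadratic spaces have generating series $1+2t+t^2$, and anisotropic hermitian spaces have series $1+t$. Let $u_n$ count the self-dual indecomposable bundles of rank $n$ on $X$ whose summands over $\bar k$ are not self-dual. The series counting indecomposable orthogonal and symplectic bundles are then $O(t)$ and $S(t)$, each multiplied by $\prod(1+t^n)^{u_n}$. This factor is even in $t$, since $u_n=0$ for odd $n$. There are $2o_1$ torsors under $\{\pm1\}$ on $X$, so the assertion follows from \eqref{eq:jacobi}.
\end{proof}

\begin{example}\label{ex:elliptic}
Let $X$ be an elliptic curve with four rational $2$-torsion points, let $D=\emptyset$, and put $N=|X(\BF_{q^2})|/|X(k)|$. By Atiyah's classification, there are $8$ absolutely indecomposable $\SL_2$-bundles on $X$. They are the two forms of each of the four twists of the nonsplit self-extension of $\sO_X$. There are only $5$ absolutely indecomposable $\PGL_2$-bundles, one of even degree and four of odd degree.

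The indecomposable bundles that split over $\BF_{q^2}$ number $(N-4)/2$ for $\SL_2$ and $(N-4)/2+3$ for $\PGL_2$. Both totals equal $N/2+6$.
\end{example}

\begin{example}\label{ex:congruence}
Let $X=\mathbb P^1$, with full flags at two rational points and a line at a third. In rank $n$ this type is a real root, so there is exactly one indecomposable parabolic vector bundle of each degree over $\bar k$ \cite{CB}. Because of the full flag, an indecomposable bundle over $k$ is absolutely indecomposable. Thus $|\Ind(\PGL_n,P^\vee)|=n$. For $\SL_n$ the degree is zero, and the trivializations of the determinant are classified by $k^\times/k^{\times n}$. So $|\Ind(\SL_n,P)|=\gcd(n,q-1)$. The two numbers agree only when $q\equiv1\pmod n$.
\end{example}

\begin{thebibliography}{BDIKP}

\bibitem[BR]{BR} P.~Bardsley and R.~W. Richardson, \emph{\'Etale slices for algebraic transformation groups in characteristic $p$}, Proc. London Math. Soc. \textbf{51} (1985).

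\bibitem[Be]{Beh} K.~Behrend, \emph{Semi-stability of reductive group schemes over curves}, Math. Ann. \textbf{301} (1995).

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem[Bo]{Bo} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem[B\v C]{BC} A.~Bouthier and K.~\v Cesnavi\v cius, \emph{Torsors on loop groups and the Hitchin fibration}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022).

\bibitem[BDIKP]{BDIKP} C.~Bu, B.~Davison, A.~Ib\'a\~nez N\'u\~nez, T.~Kinjo and T.~P\u adurariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.

\bibitem[CZ]{CZ} T.-H. Chen and X.~Zhu, \emph{Geometric Langlands in prime characteristic}, Compos. Math. \textbf{153} (2017).

\bibitem[CS]{CS} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. \textbf{244} (1979).

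\bibitem[CB]{CB} W.~Crawley-Boevey, \emph{Kac's theorem for weighted projective lines}, J. Eur. Math. Soc. \textbf{12} (2010).

\bibitem[CBV]{CBV} W.~Crawley-Boevey and M.~Van den Bergh, \emph{Absolutely indecomposable representations and Kac--Moody Lie algebras}, Invent. Math. \textbf{155} (2004).

\bibitem[DL]{DL} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. \textbf{103} (1976).

\bibitem[DeL]{DeL} J.~Denef and F.~Loeser, \emph{Motivic integration, quotient singularities and the McKay correspondence}, Compos. Math. \textbf{131} (2002).

\bibitem[DM]{DM} F.~Digne and J.~Michel, \emph{Groupes r\'eductifs non connexes}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{27} (1994).

\bibitem[DGT]{DGT} G.~Dobrovolska, V.~Ginzburg and R.~Travkin, \emph{Moduli spaces, indecomposable objects and potentials over a finite field}, arXiv:1612.01733.

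\bibitem[DP]{DP} R.~Donagi and T.~Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. \textbf{189} (2012).

\bibitem[GWZ1]{GWZa} M.~Groechenig, D.~Wyss and P.~Ziegler, \emph{Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration}, Invent. Math. \textbf{221} (2020).

\bibitem[GWZ2]{GWZb} M.~Groechenig, D.~Wyss and P.~Ziegler, \emph{Geometric stabilisation via $p$-adic integration}, J. Amer. Math. Soc. \textbf{33} (2020).

\bibitem[HLR]{HLR} T.~Hausel, E.~Letellier and F.~Rodriguez-Villegas, \emph{Positivity for Kac polynomials and DT-invariants of quivers}, Ann. of Math. \textbf{177} (2013).

\bibitem[HT]{HT03} T.~Hausel and M.~Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. \textbf{153} (2003).

\bibitem[HW]{HW} M.~Henningson and N.~Wyllard, \emph{Low-energy spectrum of $\mathcal N=4$ super-Yang--Mills on $T^3$: flat connections, bound states at threshold, and $S$-duality}, arXiv:hep-th/0703172.

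\bibitem[HN]{HN} Y.~Holla and M.~S. Narasimhan, \emph{A generalisation of Nagata's theorem on ruled surfaces}, Compos. Math. \textbf{127} (2001).

\bibitem[JY]{JY} K.~Jakob and Z.~Yun, \emph{Counting absolutely indecomposable $G$-bundles}, arXiv:2412.19116.

\bibitem[KV]{KV} D.~Kazhdan and Y.~Varshavsky, \emph{Endoscopic decomposition of certain depth zero representations}, in: Studies in Lie theory, Progr. Math. \textbf{243}, Birkh\"auser, 2006.

\bibitem[Ki]{Kin} T.~Kinjo, \emph{Multiplicative dimensional reduction}, arXiv:2511.16342.

\bibitem[KT]{KT} Y.~Kojima and Y.~Tachikawa, \emph{On homomorphisms from finite subgroups of $SU(2)$ to Langlands dual pairs of groups}, arXiv:2505.01253.

\bibitem[LS]{LS} R.~P. Langlands and D.~Shelstad, \emph{On the definition of transfer factors}, Math. Ann. \textbf{278} (1987).

\bibitem[Le]{Le} E.~Letellier, \emph{Fourier transforms of invariant functions on finite reductive Lie algebras}, Lecture Notes in Math. \textbf{1859}, Springer, 2005.

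\bibitem[Ng]{Ngo} B.~C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010).

\bibitem[QSS]{QSS} H.-G. Quebbemann, W.~Scharlau and M.~Schulte, \emph{Quadratic and Hermitian forms in additive and abelian categories}, J. Algebra \textbf{59} (1979).

\bibitem[Ri]{Ri} S.~Riche, \emph{Kostant section, universal centralizer, and a modular derived Satake equivalence}, Math. Z. \textbf{286} (2017).

\bibitem[Sc]{Sch} O.~Schiffmann, \emph{Indecomposable vector bundles and stable Higgs bundles over smooth projective curves}, Ann. of Math. \textbf{183} (2016).

\bibitem[Sh]{Shen} S.~Shen, \emph{Mirror symmetry for parabolic Higgs bundles via $p$-adic integration}, arXiv:2302.02817.

\bibitem[Sp1]{Sp76} T.~A. Springer, \emph{Trigonometric sums, Green functions of finite groups and representations of Weyl groups}, Invent. Math. \textbf{36} (1976).

\bibitem[Sp2]{Sp98} T.~A. Springer, \emph{Linear algebraic groups}, 2nd ed., Birkh\"auser, 1998.

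\bibitem[St]{St} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80} (1968).

\bibitem[SWW]{SWW} X.~Su, B.~Wang and X.~Wen, \emph{Topological mirror symmetry of parabolic Hitchin systems}, arXiv preprint, June 2022.

\bibitem[We]{We} A.~Weil, \emph{Basic number theory}, 3rd ed., Springer, 1974.

\end{thebibliography}

\end{document}
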